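# Nochka's bound for hypersurfaces, and a sharp subspace theorem for algebraic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the second main theorem and Schmidt's subspace theorem with the optimal constant $2m-n+1$ for hypersurfaces in $m$-subgeneral position on any projective variety of dimension $n$. The second main theorem has truncated counting functions and allows slowly moving targets. We deduce the optimal constant $2\delta m$ for algebraic points of degree at most $\delta$. The main step replaces Nochka's weights on the targets by weights on subspaces of a space of forms.

## 1. Introduction

Let $X\subset\mathbb P^M$ be an irreducible projective variety and let $q>m\ge1$. Forms $Q_1,\dots,Q_q$ of degrees $d_i\geq 1$ are in *$m$-subgeneral position* on $X$ if no $m+1$ of them have a common zero on $X$ over the algebraic closure. Throughout, $d=\operatorname{lcm}(d_1,\dots,d_q)$.

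### 1.1 Previous results

For hyperplanes in $\mathbb P^n$, Nochka [No] proved Cartan's conjecture that the total defect of a linearly nondegenerate holomorphic curve is at most $2m-n+1$. Ru and Wong [RW] proved the arithmetic analogue. The constant is sharp.

The same constant has been expected for hypersurfaces on any $X$ of dimension $n$ and algebraically nondegenerate curves. The case $m=n$ is due to Corvaja–Zannier [CZ1], Evertse–Ferretti [EF] and Ru [Ru]. Dethloff and Tan [DT] treated this case on $\mathbb P^n$ for moving targets, with truncation. For $m>n$ the main bounds were as follows.

| Constant | Source | Restrictions |
|---|---|---|
| $m(n+1)$ | Chen–Ru–Yan [CRY] | |
| $(m-n+1)(n+1)$ | Quang [Q] | |
| $\frac32(2m-n+1)$ | Heier–Levin [HL] | Bézout property; no truncation |
| $2m-n+1$ | Heier–Levin [HL] | $n\le3$, with $X=\mathbb P^n$ or further hypotheses; no truncation |
| $\lfloor\lambda+\frac12\rfloor+\lambda(n+1)$, where $\lambda=\frac{m-n+2}2$ | Dethloff–Quang [DQ] | weak Bézout property |

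The Bézout property says that codimension is subadditive on intersections of the targets. It can fail when $X\neq\mathbb P^n$. Nochka's constant was also obtained in [DTT], under a more restrictive definition of subgeneral position.

For curves that may be degenerate, Eremenko and Sodin [ES] obtained the constant $2m$ for hypersurfaces in general position in $\mathbb P^m$. Their proof uses potential theory and gives no truncation. With truncation, Quang and Chi [QC] obtained $3m-1$ under a Bézout hypothesis.

For algebraic points of degree at most $\delta$, Wirsing's theorem gives the sharp constant $2\delta$ on $\mathbb P^1$. Levin [Le] obtained the sharp constant $8$ for quadratic points and lines in $\mathbb P^2$. In general he obtained $\delta m(\delta m-1)(\delta n+1)/(\delta m+\delta n-2)$. Inserting Quang's bound in Levin's argument gives $(\delta m/2+1)^2$.

### 1.2 New results

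We use the standard notation $T_f(r)$. We write $N^{[L]}(r,g)$ for the counting function of the zeros of $g$, with multiplicities truncated at $L$. The symbol $\Vert$ means "for all $r$ outside a set of finite measure". A meromorphic function $\gamma$ is *small* if $\Vert\ T_\gamma(r)=o(T_f(r))$. Forms with meromorphic coefficients are in $m$-subgeneral position if they are so at some point $z_0$ where all coefficients are holomorphic.

**Theorem 1.** *Let $f=(f_0:\dots:f_M):\mathbb C\to X$ be a nonconstant holomorphic curve, in reduced representation. Let $Q_1,\dots,Q_q$ be forms with small coefficients, in $m$-subgeneral position on $X$, with $Q_i(f)\not\equiv0$. Let $K$ be the field generated over $\mathbb C$ by their coefficients. Let $n$ be the transcendence degree over $K$ of the field generated by the ratios of the nonzero $f_l$. Then for every $0<\varepsilon\le1$ there is an integer $L$ such that*
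$$\Vert\quad \bigl(q-(2m-n+1)-\varepsilon\bigr)T_f(r)\le\sum_{i=1}^q\frac1{d_i}N^{[L]}(r,Q_i(f)).$$
*For constant coefficients, $L$ depends only on $M,\deg X,d,m,\varepsilon$. If moreover $f(\mathbb C)$ is Zariski dense in $X$, one may take*
$$L=e\binom{u+n}{n},\qquad e=d^n\deg X,\qquad u=e+\bigl\lceil 2e(n^2+n+2m+2)/\varepsilon\bigr\rceil .$$

For constant coefficients, $n\ge1$ is the dimension of the Zariski closure of $f(\mathbb C)$. So Theorem 1 also gives the Eremenko–Sodin inequality with a truncation level independent of $f$ and $q$. Unlike Nochka's level for hyperplanes, our level depends on $\varepsilon$.

Now let $k$ be a number field and $S$ a finite set of its places. For a place $w$ of a finite extension $k'$, let $|\cdot|_w$ extend a standard absolute value of $\mathbb Q$, and put $n_w=[k'_w:\mathbb Q_w]/[k':\mathbb Q]$. All norms $\|x\|$ are maximum norms. For $P=[x]\in\mathbb P^M(k')$ put
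$$h(P)=\sum_w n_w\log\|x\|_w,\qquad m_S(Q,P)=\sum_{w\text{ above }S}n_w\log\frac{\|x\|_w^{\deg Q}}{|Q(x)|_w}.$$
In the next two theorems, $X$ and the $Q_i$ are defined over $k$, the $Q_i$ are in $m$-subgeneral position on $X$, and none of them vanishes identically on $X$.

**Theorem 2.** *Let $n=\dim X$ and $\varepsilon>0$. For all $P\in X(k)$ outside a proper Zariski closed subset,*
$$\sum_{i=1}^q\frac{m_S(Q_i,P)}{d_i}\le(2m-n+1+\varepsilon)h(P)+O(1).$$

**Theorem 3.** *Let $\delta\ge1$ be an integer and $\varepsilon>0$. For all $P\in X(\bar k)$ with $[k(P):k]\le\delta$ and $\prod_iQ_i(P)\ne0$,*
$$\sum_{i=1}^q\frac{m_S(Q_i,P)}{d_i}\le(2\delta m+\varepsilon)h(P)+O(1).$$

Both constants are optimal for all $m\ge n\ge1$ and all $\delta$ (§7). Theorem 3 is new even for hyperplanes in general position in $\mathbb P^n$. There it is the arithmetic counterpart of Stoll's theorem on algebroid curves, stated in [Le, §1]. In §7 we also extend the results to closed subschemes.

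### 1.3 Method

We follow the scheme of [DT], which builds on [CZ1] and [Ru]. One filters the forms of large degree by monomials in the $Q_i$ and takes Wronskians of adapted bases. Moving coefficients are absorbed by the device of Steinmetz and Shirosaki.

For $m>n$, averaging the filtration over the whole space of forms loses too much. We average over several subspaces instead, with weights that work for all the filtrations at once (Theorem 4).

Several ingredients come from elsewhere. The use of subspaces is in the spirit of Faltings–Wüstholz [FW]. The quantity $\deg w_c$ below is the Hilbert weight of [EF]. In §3, the update rule in Step 3 is that of the Misra–Gries counting algorithm [MG], and the quadratic potential in Step 4 is that of Blackwell's approachability theorem [Bl].

## 2. Filtrations

A *filtration* on a finite-dimensional $K$-vector space $V$ is a function $w:V\to\mathbb R\cup\{\infty\}$ such that:

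- $w(x)=\infty$ exactly when $x=0$;
- $w(ax)=w(x)$ for $a\in K^*$;
- $w(x+y)\ge\min(w(x),w(y))$.

A basis is *adapted* to $w$ if each subspace $\{w\ge t\}$ is spanned by part of it. Equivalently, $w(\sum a_lx_l)=\min\{w(x_l):a_l\neq0\}$.

The multiset of values of $w$ on an adapted basis does not depend on the basis. Its sum is denoted $\deg w$. Its largest element, denoted $\max w$, is the maximum of $w$ on $V\setminus\{0\}$. The sum of $w$ over an arbitrary basis is at most $\deg w$. Hence $w\ge w'+t$ implies $\deg w\ge\deg w'+t\dim V$.

For a nonzero subspace $U\subset V$ put
$$\mu(w,U)=\deg(w|_U)/\dim U.$$

Any two filtrations $w,w'$ have a common adapted basis [CZ2, Lemma 3.2]. Choose one. Let $w\oplus w'$ be the filtration to which this basis is adapted and which equals $w+w'$ on it. A minimum of sums is at least the sum of the minima, so
$$(w\oplus w')(x)\ge w(x)+w'(x)\qquad\text{for all }x\in V. \tag{1}$$

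## 3. Weights on subspaces

Let $R=\bigoplus_{u\ge0}R_u$ be a graded domain over a field $K=R_0$, generated by nonzero elements $s_1,\dots,s_q\in R_1$. Assume that for some integer $e\ge1$,
$$R_e=\sum_{i\in I}s_iR_{e-1}\qquad\text{for every } I\subset\{1,\dots,q\}\text{ with }|I|=m+1. \tag{2}$$
Put $H(u)=\dim R_u$ and $A(u)=\sum_{j=0}^{u-1}H(j)$.

Fix $u>e$. For $c\in\mathbb R_{\ge0}^q$ put $|c|=\sum c_i$, and define a filtration $w_c$ on $R_u$ by
$$\{w_c\ge t\}=\operatorname{span}\{s^\alpha:\ |\alpha|=u,\ c\cdot\alpha\ge t\}.$$
It is the smallest filtration with $w_c(s^\alpha)\ge c\cdot\alpha$ for all $\alpha$, and it is nondecreasing in $c$. Let $\mathcal C$ be the set of $c\in\mathbb R^q_{\ge0}$ with at most $m$ nonzero entries.

**Theorem 4.** *There are finitely many nonzero subspaces $V_j\subset R_u$ and numbers $\theta_j>0$ such that*
$$\sum_j\theta_j\,\mu(w_c,V_j)\ge u|c|\quad\text{for all }c\in\mathcal C,$$
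*and*
$$\sum_j\theta_j\le\Theta(u):=\frac{(2m+2)u}{u-e}-\frac{uH(u)}{A(u)}.$$

*Proof.* Put
$$b=u-e+1,\qquad \rho=\frac{bH(u)}{A(u)},\qquad \kappa=m+1-\rho.$$
Write $\mathbf 1_I$ for the indicator vector of $I$.

**Step 1: raising $m+1$ weights.** Let $|I|=m+1$, let $a\ge0$ be supported in $I$, and let $t\ge0$. We claim that
$$w_{a+t\mathbf 1_I}\ge w_a+bt. \tag{3}$$
If a monomial has degree at least $e$ in the variables outside $I$, rewrite a degree $e$ factor in those variables using (2). Repeating this expresses any $s^\alpha\in R_u$ as a linear combination of monomials $s^\beta$ with $\beta_i\ge\alpha_i$ for $i\in I$ and $\sum_{i\in I}\beta_i\ge b$. Each of these satisfies $(a+t\mathbf 1_I)\cdot\beta\ge a\cdot\alpha+bt$. The minimality of $w_a$ gives (3).

**Step 2: the excess function.** For $c\in\mathbb R^q_{\ge0}$ define
$$\Phi(c)=|c|-\frac{\deg w_c}{A(u)}.$$
Choosing monomials greedily in decreasing order of $c\cdot\alpha$ produces an adapted basis on which $w_c(s^\alpha)=c\cdot\alpha$. Hence $\deg w_c$ is the maximum of $\sum c\cdot\alpha$ over all monomial bases. In particular it is homogeneous and subadditive in $c$.

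If $c$ is the $i$-th unit vector, then $\{w_c\ge j\}=s_i^jR_{u-j}$ for $1\le j\le u$. This space has dimension $H(u-j)$ because $R$ is a domain. So $\deg w_c=A(u)$ for unit vectors, and $\deg w_c\le A(u)|c|$ in general. Consequently
$$0\le\Phi(c)\le|c|,\qquad \Phi(c+c')\ge\Phi(c)+\Phi(c'), \tag{4}$$
and $\Phi$ is nondecreasing.

Taking degrees in (3) gives $\Phi(a+t\mathbf 1_I)\le\Phi(a)+\kappa t$. The case $a=0$ shows that $\kappa\ge0$. Choosing $I\supset\operatorname{supp}c$ and using monotonicity, we obtain
$$\Phi(c)\le\Phi(a)+\kappa\|c-a\|_\infty\qquad\text{whenever }0\le a\le c\text{ and }c\in\mathcal C. \tag{5}$$

**Step 3: iterated sums have a large maximum.** Let $c_1,c_2,\dots$ be vectors in $\mathcal C$. Let $\zeta_0=w_0$, which is zero on all nonzero vectors. Let $\zeta_1,\zeta_2,\dots$ be filtrations with $\zeta_r\ge\zeta_{r-1}+w_{c_r}$. We claim that
$$2\kappa\max\zeta_r\ge b\sum_{l=1}^r\Phi(c_l). \tag{6}$$

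Start with $a_0=0\in\mathbb R^q$ and $\tau_0=0$. Let $t_r$ be the $(m+1)$-st largest entry of $a_{r-1}+c_r$, and put
$$a_r=(a_{r-1}+c_r-t_r\mathbf 1)_+,\qquad \tau_r=\tau_{r-1}+t_r.$$
Here $\mathbf 1=(1,\dots,1)$, and the positive part is taken entrywise. Then $a_r\in\mathcal C$. If $I$ indexes $m+1$ largest entries of $a_{r-1}+c_r$, then $a_r$ is supported in $I$ and $a_{r-1}+c_r\ge a_r+t_r\mathbf 1_I$.

We first show by induction that
$$\zeta_r\ge w_{a_r}+b\tau_r. \tag{7}$$
This holds for $r=0$. The case $r-1$ gives $\zeta_r(s^\alpha)\ge(a_{r-1}+c_r)\cdot\alpha+b\tau_{r-1}$ for all $\alpha$. By minimality and (3),
$$\zeta_r\ge w_{a_{r-1}+c_r}+b\tau_{r-1}\ge w_{a_r}+bt_r+b\tau_{r-1},$$
which is (7). Evaluating (7) at the nonzero vectors $s_i^u$ and using $u\ge b$ gives
$$\max\zeta_r\ge b\,(\|a_r\|_\infty+\tau_r). \tag{8}$$

Next, since $0\le a_r\le a_{r-1}+c_r$, we can write $a_r=a'+c'$ with $0\le a'\le a_{r-1}$ and $0\le c'\le c_r$. The vectors $a_{r-1}-a'$ and $c_r-c'$ are nonnegative, and their sum has all entries at most $t_r$. Applying (5) twice and then (4),
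$$\Phi(a_{r-1})+\Phi(c_r)\le\Phi(a')+\Phi(c')+2\kappa t_r\le\Phi(a_r)+2\kappa t_r.$$
Sum these inequalities and use (5) with $a=0$:
$$\sum_{l=1}^r\Phi(c_l)\le\Phi(a_r)+2\kappa\tau_r\le2\kappa(\|a_r\|_\infty+\tau_r).$$
Together with (8), this proves (6).

**Step 4: existence of the subspaces.** We claim that there are finitely many nonzero subspaces $V_j$ and numbers $p_j>0$ with $\sum p_j=1$ such that
$$2\kappa\sum_jp_j\,\mu(w_c,V_j)\ge b\,\Phi(c)-|c|\qquad\text{for all }c\in\mathcal C. \tag{9}$$
If $\kappa=0$, then $\Phi=0$ on $\mathcal C$ by (5), and any choice works.

Suppose that $\kappa>0$ and that the claim is false. Put $g(c)=(b\Phi(c)-1)/(2\kappa)$. By homogeneity, for every family $(V_j,p_j)$ there is $c\in\mathcal C$ with
$$|c|=1,\qquad \sum_jp_j\,\mu(w_c,V_j)<g(c). \tag{10}$$

We shall choose $c_1,c_2,\ldots\in\mathcal C$ with $|c_r|=1$. Starting from $\zeta_0=w_0$, define
$$\zeta_r=\zeta_{r-1}\oplus w_{c_r},\qquad \sigma_r=\sum_{l=1}^rg(c_l),\qquad D_r=\sum_x\bigl((\zeta_r(x)-\sigma_r)_+\bigr)^2,$$
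where $x$ runs over any basis adapted to $\zeta_r$. Note that $D_0=0$.

To choose $c_r$, put $\xi=(\zeta_{r-1}-\sigma_{r-1})_+$. If $\xi$ vanishes on all nonzero vectors, take any $c_r\in\mathcal C$ with $|c_r|=1$. Otherwise let $\xi_1>\dots>\xi_J$ be its positive finite values, and put $\xi_{J+1}=0$. Take
$$V_j=\{\xi\ge\xi_j\},\qquad p_j\ \text{proportional to}\ (\xi_j-\xi_{j+1})\dim V_j,$$
and choose $c_r$ as in (10).

Let $x$ run over the common adapted basis used to form $\zeta_r$, and put $\eta(x)=w_{c_r}(x)-g(c_r)$. The basis vectors lying in $V_j$ form a basis of $V_j$ adapted to the restriction of $w_{c_r}$. Therefore
$$\sum_x\xi(x)\eta(x)=\sum_j(\xi_j-\xi_{j+1})\dim V_j\,\bigl(\mu(w_{c_r},V_j)-g(c_r)\bigr)\le0.$$
The left side is also $\le 0$ when $\xi$ vanishes. For real $y,y'$ we have $((y+y')_+)^2\le(y_++y')^2$. Hence
$$D_r\le\sum_x(\xi(x)+\eta(x))^2\le D_{r-1}+\sum_x\eta(x)^2\le D_{r-1}+C.$$
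The constant $C$ is independent of $r$, because $0\le w_{c_r}(x)\le u$ and $0\le\Phi(c_r)\le1$.

It follows that $\max\zeta_r\le\sigma_r+\sqrt{Cr}$. On the other hand, (1) and (6) give $\max\zeta_r\ge\sigma_r+r/(2\kappa)$. This is a contradiction for large $r$, so (9) holds.

**Step 5: conclusion.** By definition, $\rho\,\mu(w_c,R_u)=b(|c|-\Phi(c))$. Adding this to (9) gives
$$\rho\,\mu(w_c,R_u)+2\kappa\sum_jp_j\,\mu(w_c,V_j)\ge(u-e)|c|.$$
Multiply by $u/(u-e)$, include $R_u$ among the subspaces, and discard zero weights. The total weight is $(2m+2-\rho)\,u/(u-e)$. This is at most $\Theta(u)$ because $b>u-e$. ∎

## 4. A local inequality

In this section $K$ is a field of characteristic zero and $Z\subset X\subset\mathbb P^M_K$ are integral closed subschemes, with $n=\dim Z$. The forms $Q_i$ all have degree $d$ and are in $m$-subgeneral position on $X$. None of them vanishes identically on $Z$.

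Let $s_i$ be the class of $Q_i$ in the homogeneous coordinate ring $K[Z]$. Let $R=K[s_1,\dots,s_q]$, graded so that $\deg s_i=1$. The morphism $(Q_1:\dots:Q_q)$ is finite on $Z$, so $R$ has Krull dimension $n+1$.

**Lemma 5.** *Condition (2) holds with $e=d^{\dim X}\deg X$.*

*Proof.* Condition (2) passes to quotients, so we may assume $Z=X$. Given $I$, choose general linear combinations $y_0,\dots,y_n$ of the $s_i$ with $i\in I$. They have no common zero on $X$. Thus the domain $\bigoplus_jK[X]_{dj}$ is finite over the polynomial ring $K[y_0,\dots,y_n]$. Comparing Hilbert polynomials shows that its rank is $e$.

The polynomial ring is integrally closed, so every $\ell\in R_1$ satisfies a monic equation of degree at most $e$ over it. We may take this equation homogeneous. Hence $\ell^e\in\sum_{i\in I}s_iR_{e-1}$. In characteristic zero the powers $\ell^e$ span $R_e$. ∎

**Lemma 6.** *Let $0<\varepsilon\le1$. There is $u>e$, bounded in terms of $M,d,e,m,\varepsilon$ only, such that*
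$$\Theta(u)\le2m-n+1+\varepsilon\le u.$$
*If $K=\mathbb C$ and $Z=X$, one may take $u=e+\lceil e(n^2+n+2m+2)/\varepsilon\rceil$, and then $H(u)\le e\binom{u+n}n$.*

*Proof.* Put $u_1=e+\lceil(4m+4)e/\varepsilon\rceil$ and $\sigma=n+1-\varepsilon/2$. Any $u\ge u_1$ with $uH(u)/A(u)\ge\sigma$ satisfies both inequalities.

Suppose there is no such $u$ with $u_1\le u<u_2$. In that range $A(u+1)=A(u)+H(u)\le(1+\sigma/u)A(u)$. Hence $A(u_2)\le A(u_1)u_2^\sigma$. We also have
$$\binom{j+n}n\le H(j)\le\binom{dj+M}M.$$
The lower bound gives $A(u_2)\ge u_2^{n+1}/(n+1)!$, and therefore $u_2^{\varepsilon/2}\le(n+1)!\,A(u_1)$. The upper bound now bounds $u_2$ as required.

For the last assertion, let $\Delta\le e$ be the degree of $\operatorname{Proj}R\subset\mathbb P^{q-1}$. It equals the rank of $R$ over $K[y_0,\dots,y_n]$. Chardin's bound for the Hilbert function of a variety [Ch] states that $H(j)\le\Delta\binom{j+n}n$. So $A(u)\le\frac{\Delta u}{n+1}\binom{u+n}n$.

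By the primitive element theorem, there is $\ell\in R_1$ such that $1,\ell,\dots,\ell^{\Delta-1}$ are independent over $K[y_0,\dots,y_n]$. So $H(u)\ge\Delta\binom{u-e+n}n$. Hence
$$\frac{uH(u)}{A(u)}\ge(n+1)(1-e/u)^n\ge n+1-\frac{n(n+1)e}{u}.$$
This gives $\Theta(u)\le2m-n+1+(n^2+n+2m+2)e/(u-e)$, which proves the assertion. ∎

Fix $u>e$ and take $V_j,\theta_j$ from Theorem 4. Put $\theta=\sum\theta_j$ and $M_j=\dim V_j$. We represent elements of $R_u$ by forms of degree $du$.

The next statement will be applied to absolute values of number fields, to values of functions at a point, and to orders of vanishing. We therefore state it for multiplicative seminorms.

**Proposition 7.** *There are finite nonempty sets $\mathcal B_j$ of bases of $V_j$, a finite set $\Gamma\subset K$, and a constant $C$ with the following property.*

*Let $x$ be a point of the affine cone over $Z$, with coordinates in a field $F\supset K$. Let $|\cdot|$ be a multiplicative seminorm on a subring of $F$ containing $\Gamma$ and the coordinates of $x$. Assume $|Q_i(x)|\neq0$ for all $i$. Put*
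$$\lambda(G)=\log\frac{\|x\|^{\deg G}}{|G(x)|},\qquad \Lambda_j=\max_{B\in\mathcal B_j}\frac1{M_j}\sum_{G\in B}\lambda(G),\qquad E=\iota+\max_{\gamma\in\Gamma}\log^+|\gamma|,$$
*where $\iota=0$ if the seminorm is ultrametric and $\iota=1$ otherwise. Then*
$$u\sum_{i=1}^q\lambda(Q_i)\le\sum_j\theta_j\Lambda_j+CE. \tag{11}$$

*Proof.* Each subspace $\{w_c\ge t\}$ is spanned by monomials. So the filtrations $w_c$ induce only finitely many flags on $V_j$. Let $\mathcal B_j$ contain one adapted basis for each flag.

Let $\Gamma$ contain the coefficients of the $Q_i$ and of the chosen basis elements. Let it also contain the coefficients in the following finitely many identities in $K[Z]$.

* For each $I$ with $|I|=m+1$ and each coordinate $x_l$, one Nullstellensatz identity $x_l^a=\sum_{i\in I}G_{l,i}Q_i$, with $G_{l,i}$ homogeneous of degree $a-d$.
* For each chosen basis element $G$ and each set of monomials $s^\alpha\in R_u$ whose span contains $G$, one expression of $G$ in those monomials.

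Below, $C$ denotes constants that depend only on these choices.

The triangle inequality gives $\lambda(Q_i)\ge-CE$. The first identities give $\min_{i\in I}\lambda(Q_i)\le CE$ whenever $|I|=m+1$. So the $(m+1)$-st largest of the numbers $\lambda(Q_i)$, call it $t$, satisfies $|t|\le CE$.

Put $c_i=(\lambda(Q_i)-t)_+$. Then $c\in\mathcal C$ and $|c_i-\lambda(Q_i)|\le CE$ for all $i$. Hence $\lambda(Q^\alpha)\ge c\cdot\alpha-CE$ for $|\alpha|=u$. The second identities now give $\lambda(G)\ge w_c(G)-CE$ for each chosen basis element $G$.

Using the basis in $\mathcal B_j$ adapted to $w_c$, we get $\Lambda_j\ge\mu(w_c,V_j)-CE$. Theorem 4 gives (11). ∎

## 5. Proof of Theorem 1

Replacing $Q_i$ by $Q_i^{d/d_i}$, we may assume that all degrees equal $d$. This is allowed because $N^{[L]}(r,g^a)\le aN^{[L]}(r,g)$.

The $Q_i$ are in $m$-subgeneral position on $X_K$. Indeed, for $|I|=m+1$ and large $a$, the map $\bigoplus_{i\in I}\mathbb C[X]_{a-d}\to\mathbb C[X]_a$ given by the $Q_i(z_0)$ is onto. A maximal minor that is nonzero at $z_0$ is nonzero in $K$. So the corresponding map over $K$ is onto.

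Let $Z\subset X_K$ be defined by the forms $G$ over $K$ with $G(f)\equiv0$. It is integral of dimension $n$. Choose $u$ by Lemma 6, with $\varepsilon/2$ in place of $\varepsilon$. Then
$$\theta\le2m-n+1+\varepsilon/2\le u.$$
Take $\mathcal B_j$ and $\Gamma$ from Proposition 7. Enlarge $\Gamma$ so that it contains $1$ and the entries of all transition matrices between bases in the same $\mathcal B_j$.

**The Wronskians.** As in [DT], let $\mathcal L_p$ be the $\mathbb C$-span of the products of $p$ elements of $\Gamma$. These spaces increase with $p$, and their dimensions grow at most polynomially. So we can fix $p$ such that $t=\dim\mathcal L_p$ and $t'=\dim\mathcal L_{p+1}$ satisfy
$$t'\le2t,\qquad \theta t'/t\le2m-n+1+3\varepsilon/4. \tag{12}$$
Put $L=t'H(u)$. For constant coefficients $t=t'=1$, so Lemma 6 gives the stated bounds on $L$.

Fix $B_j^0\in\mathcal B_j$. The functions $G(f)$ with $G\in B^0_j$ are linearly independent over $K$. Hence
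$$\mathcal E_j=\sum_{G\in B_j^0}\mathcal L_{p+1}\,G(f)$$
has dimension $\ell_j=t'M_j\le L$ over $\mathbb C$. Let $W_j\not\equiv0$ be the Wronskian of a basis of $\mathcal E_j$.

Fix a basis $\beta_1,\dots,\beta_t$ of $\mathcal L_p$. For each $B\in\mathcal B_j$, the $tM_j$ functions $\beta_aG(f)$ with $G\in B$ lie in $\mathcal E_j$ and are independent over $\mathbb C$. Extend them to a basis $\widehat B$ of $\mathcal E_j$. The Wronskian of $\widehat B$ is a nonzero constant multiple of $W_j$.

Define
$$\Psi=\sum_i\log|Q_i(f)|-\sum_j\frac{\theta_j}{utM_j}\log|W_j|,\qquad \nu(z)=\sum_i\operatorname{ord}_zQ_i(f)-\sum_j\frac{\theta_j}{utM_j}\operatorname{ord}_zW_j.$$
By Jensen's formula, the mean of $\Psi$ over $|z|=r$ is $N(r,\nu)+O(1)$. We bound this quantity from both sides.

**Lower bound.** For $z$ outside a discrete set, apply Proposition 7 with $x=f$ and the seminorm $g\mapsto|g(z)|$. The elements of $\Gamma$ are small, so the mean of $E$ over $|z|=r$ is $o(T_f(r))$ outside a set of finite measure.

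Put
$$\psi=\sum_j\sum_{B\in\mathcal B_j}\log^+\frac{|W_j|}{\prod_{g\in\widehat B}|g|}.$$
The quotient of a Wronskian by the product of its functions is unchanged when all the functions are divided by the first one. It is therefore a polynomial in expressions $\varphi^{(a)}/\varphi$, where $\varphi$ is a ratio of two elements of $\widehat B$. Such ratios satisfy $\Vert\ T_\varphi(r)=O(T_f(r))$. By the lemma on the logarithmic derivative, the mean of $\psi$ is $o(T_f(r))$ outside a set of finite measure.

Every $g\in\widehat B$ satisfies $\log|g|\le du\log\|f\|+CE$. For the elements $\beta_aG(f)$ we have the sharper bound
$$\log|\beta_aG(f)|\le du\log\|f\|-\lambda(G)+CE.$$
Taking the basis $B$ that attains $\Lambda_j$ gives
$$\log|W_j|\le t'M_j\,du\log\|f\|-tM_j\Lambda_j+CE+\psi.$$
With (11), this yields $\Psi\ge(q-\theta t'/t)\,d\log\|f\|-C(E+\psi)$. Therefore
$$\Vert\quad N(r,\nu)\ge(q-\theta t'/t)\,d\,T_f(r)-o(T_f(r)). \tag{13}$$

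**Upper bound.** Now fix any $z\in\mathbb C$ and apply Proposition 7 with $x=f$ and $|g|=\exp(-\operatorname{ord}_zg)$. The representation of $f$ is reduced, so $\lambda(G)=\operatorname{ord}_zG(f)$. Here $E=\pi(z)$, the largest pole order at $z$ of an element of $\Gamma$. We have $\Vert\ N(r,\pi)=o(T_f(r))$.

Every element of $\mathcal E_j$ or $\mathcal L_p$ has order at least $-C\pi(z)$. Each differentiation lowers the order by at most one. Expanding the Wronskian of $\widehat B$ therefore gives
$$\operatorname{ord}_zW_j\ge t\sum_{G\in B}\operatorname{ord}_zG(f)-\binom{\ell_j}2-C\pi(z).$$
By (12), $\binom{\ell_j}2\le tM_jL$. Hence
$$\frac{\operatorname{ord}_zW_j}{tM_j}\ge\Lambda_j-L-C\pi(z).$$
From (11) and $\theta\le u$ we obtain $\nu(z)\le L+C\pi(z)$.

We also have $\operatorname{ord}_zW_j\ge-C\pi(z)$. Indeed, if $\pi(z)=0$ then $W_j$ is holomorphic at $z$. Otherwise $\pi(z)\ge1$, and the loss from differentiation is absorbed into $C$. So $\nu(z)\le\sum_i\operatorname{ord}_zQ_i(f)+C\pi(z)$.

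Together the two bounds give
$$\nu(z)\le\sum_i\min\bigl(L,(\operatorname{ord}_zQ_i(f))_+\bigr)+C\pi(z).$$
Thus $\Vert\ N(r,\nu)\le\sum_iN^{[L]}(r,Q_i(f))+o(T_f(r))$. Combining this with (12) and (13) proves Theorem 1. ∎

## 6. Proofs of Theorems 2 and 3

We use the Subspace Theorem of Schmidt and Schlickewei in the following standard form [BG, Chapter 7].

*Let $\mathcal B$ be a finite set of bases of the linear forms on $k^\ell$, and let $\eta>0$. For all $y\in k^\ell$ outside finitely many proper subspaces,*
$$\sum_{v\in S}n_v\max_{B\in\mathcal B}\sum_{G\in B}\log\frac{\|y\|_v}{|G(y)|_v}\le(\ell+\eta)h(y)+O(1).$$

As before, we may assume that all $d_i$ equal $d$.

**Proof of Theorem 2.** Apply §4 with $K=k$ and $Z=X$, using Lemma 6 with $\varepsilon/2$. This only requires $X$ to be integral over $k$. For $P=[x]\in X(k)$, write $\Lambda_{j,v}$ for the quantity $\Lambda_j$ formed with $|\cdot|_v$.

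Fix $j$ and a basis of $V_j$. Let $y\in k^{M_j}$ be the vector of values of this basis at $x$. A nonzero element of $V_j$ does not vanish identically on $X$. So $y$ avoids the exceptional subspaces when $P$ lies outside a proper closed subset of $X$. For such $P$,
$$\sum_{v\in S}n_v\Lambda_{j,v}\le(1+\eta)h(y)+\sum_{v\in S}n_v\log\frac{\|x\|_v^{du}}{\|y\|_v}+O(1).$$

At every place, $\log(\|x\|_v^{du}/\|y\|_v)$ is bounded below by a constant, and that constant is zero for almost all $v$. Hence the last sum is at most $du\,h(P)-h(y)+O(1)$. For the same reason, $h(y)\le du\,h(P)+O(1)$. Therefore
$$\sum_{v\in S}n_v\Lambda_{j,v}\le(1+\eta)\,du\,h(P)+O(1).$$
Summing (11) over $v\in S$ with weights $n_v$ gives
$$\sum_i m_S(Q_i,P)\le(1+\eta)\,\theta\,d\,h(P)+O(1).$$
Taking $\eta$ small proves the theorem. ∎

**Proof of Theorem 3.** We use Noetherian induction and symmetric powers, as in [Le, §4]. Levin credits the use of symmetric powers to Stoll and to Ru–Wang.

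First let $\delta=1$, and allow $X$ to be any closed subset defined over $k$. It suffices to treat each irreducible component over $k$. Components contained in some $\{Q_i=0\}$ contribute no points, and components of dimension zero contribute finitely many. On a component of dimension $n\ge1$, Theorem 2 gives the constant $2m-n+1\le2m$ outside a proper closed subset. Noetherian induction completes this case.

For general $\delta$, let $Y\subset\mathbb P^{q-1}$ be the image of $X$ under the morphism $(Q_1:\dots:Q_q)$. By functoriality of heights and proximity functions, it suffices to treat $Y$ with the coordinate forms $y_1,\dots,y_q$. At each point of $Y$, at most $m$ coordinates vanish.

Consider points $P\in Y(\bar k)$ of degree exactly $g\le\delta$. If $q\le gm$, the trivial bound $m_S(y_i,P)\le h(P)$ suffices. So assume $q>gm$. Choose coordinates for $P$ in $k(P)$, with conjugates $y^{(1)},\dots,y^{(g)}$, and put
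$$F_P=\prod_{a=1}^g\bigl(y_1^{(a)}T_1+\dots+y_q^{(a)}T_q\bigr)\in k[T_1,\dots,T_q].$$
The same formula defines a morphism from $Y^g$ to the projective space of forms of degree $g$. Its image $Y_g$ is closed and defined over $k$, and $[F_P]\in Y_g(k)$.

Let $\ell_i$ be the linear form "coefficient of $T_i^g$". On the product above it takes the value $\prod_ay_i^{(a)}$. Hence $\ell_1,\dots,\ell_q$ are in $gm$-subgeneral position on $Y_g$.

Extend each $|\cdot|_v$ to $\bar k$. The lemmas of Gauss and Gelfond [BG, §1.6] give
$$\log\|F_P\|_v=\sum_a\log\|y^{(a)}\|_v+O(1),$$
with no error at finite places. Therefore
$$h([F_P])=g\,h(P)+O(1),\qquad m_S(\ell_i,[F_P])=g\,m_S(y_i,P)+O(1).$$
The case $\delta=1$, applied to $Y_g$, gives $\sum_im_S(y_i,P)\le(2gm+\varepsilon)h(P)+O(1)$. ∎

## 7. Closed subschemes and sharpness

Let $X$ be a geometrically integral projective variety of dimension $n\geq1$, and let $\mathcal A$ be an ample Cartier divisor. For a nonempty proper closed subscheme $Y$, let $\pi$ be the blow-up along $Y$, with exceptional divisor $E_Y$. The Seshadri constant is
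$$\epsilon_Y(\mathcal A)=\sup\{\gamma:\pi^*\mathcal A-\gamma E_Y\text{ is nef}\}.$$
We use proximity functions of subschemes as in [HL].

**Corollary 8.** *Let $q>m\ge n$. Let $Y_1,\dots,Y_q$ be nonempty proper closed subschemes such that $\dim\bigcap_{i\in I}Y_i\le m-|I|$ for $1\le|I|\le m+1$, where $\dim\emptyset=-1$.*

*Over a number field, Theorems 2 and 3 hold for points outside $\bigcup Y_i$, with left side $\sum_i\epsilon_{Y_i}(\mathcal A)\,m_S(Y_i,P)$ and with $h_{\mathcal A}$ in place of $h$.*

*Over $\mathbb C$, every holomorphic curve $f:\mathbb C\to X$ with Zariski dense image satisfies*
$$\Vert\quad\sum_i\epsilon_{Y_i}(\mathcal A)\,m_f(r,Y_i)\le(2m-n+1+\varepsilon)T_{f,\mathcal A}(r).$$

This removes both the factor $3/2$ and the Bézout hypothesis from [HL, Theorem 1.6].

*Proof.* Choose rational numbers $0<\gamma_i<\epsilon_{Y_i}(\mathcal A)$. For $a$ large and divisible, $a\mathcal A$ is very ample, and the sections of $\mathcal O(a\mathcal A)\otimes\mathcal I_{Y_i}^{a\gamma_i}$ have no common zero outside $Y_i$ [La, §5.4]. Let $Q_i$ be a general such section. It is a linear form in the embedding given by $a\mathcal A$. Its Weil functions satisfy $\lambda_{Q_i}\ge a\gamma_i\lambda_{Y_i}-O(1)$.

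Let $|I|=m+1$ and $J\subset I$. Consider the points that lie in $Y_i$ for all $i\in J$ and in no $Y_i$ with $i\in I\setminus J$. This set has dimension at most $m-|J|$. So the $m+1-|J|$ general sections $Q_i$ with $i\in I\setminus J$ have no common zero on it. These sets cover $X$ as $J$ varies, so the $Q_i$ are in $m$-subgeneral position.

Apply Theorems 1–3, together with the first main theorem in the analytic case, taking $\gamma_i$ close to $\epsilon_{Y_i}(\mathcal A)$. For Theorem 3, note that the $Q_i$ can be chosen nonzero at any given closed point outside $\bigcup Y_i$. By quasi-compactness, finitely many choices cover $X\setminus\bigcup Y_i$. ∎

**Sharpness.** The following standard constructions work for all $m\ge n\ge1$. Take $X=\mathbb P^n$. Let $S$ contain the archimedean places and have $|S|\ge2$, so that there are infinitely many $S$-units.

*Theorem 2.* Take $m$ general hyperplanes through $(1:0:\dots:0)$, together with $\{x_0=0\}$ repeated $m-n+1$ times. These $2m-n+1$ hyperplanes are in $m$-subgeneral position. Fix general $a_1,\dots,a_n\in k$ and let $\omega$ run over the $S$-units. At $P=(\omega:a_1:\dots:a_n)$, each of the hyperplanes has proximity function $h(P)+O(1)$. The lines so obtained are Zariski dense, so $2m-n+1$ cannot be lowered.

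*Theorem 3.* Take $2\delta$ distinct $k$-points on a line, and $m$ general hyperplanes through each. These $2\delta m$ hyperplanes are in $m$-subgeneral position. Let $\varphi$ be a rational function of degree $\delta$ on the line, with zeros at $\delta$ of the points and poles at the others. The preimages under $\varphi$ of the $S$-units form an infinite set of points of degree at most $\delta$. On this set each hyperplane has proximity function $h(P)+O(1)$. So $2\delta m$ cannot be lowered.
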